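# Symplectic fillings for contact structures on Brieskorn manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Brieskorn manifold $W_k^{2n-1}$ is supported by an open book whose monodromy is a $k$-fold Dehn twist, so it bounds a Lefschetz fibration with $k$ singular fibres. We show that for $n\ge 3$ every symplectically aspherical filling is diffeomorphic to this one, apart from an Arf invariant that we leave undetermined for $n=15,31,63$.

## 0. Introduction

A contact open book whose monodromy is written as a product of right-handed Dehn twists comes with a filling, the Lefschetz fibration with one singular fibre for each twist. Van Koert and Niederkrüger [vKN05] proved that $W_k^{2n-1}$, the link of $z_0^k+z_1^2+\dots+z_n^2$, is supported by the open book with page $T^*S^{n-1}$ and monodromy the $k$-th power of the Dehn twist. The resulting filling is the Milnor fibre $V_k$. We prove a converse.

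**Theorem.** *Let $n\ge3$ and $k\ge1$, and let $V$ be a symplectically aspherical strong filling of $W_k^{2n-1}$.*

1. *$V$ is $(n-1)$-connected and parallelizable. Its reduced homology is $H_n(V)\cong\mathbb Z^{k-1}$, with the intersection form of $V_k$.*
2. *$V$ is diffeomorphic to $V_k$, except possibly when $n\in\{15,31,63\}$, $k\ge3$ and $k\not\equiv2 \pmod 4$. In those cases at most one other diffeomorphism type can occur, which differs from $V_k$ by the Arf invariant.*

Blowing up shows that asphericity is needed. We have not been able to remove the exception in (2), and we make no claim about the symplectic deformation type.

For $n=2$ the fillings are known from work of McDuff, Lisca and Ohta–Ono; see [Lis08, OO05]. For $n\geq 3$, the case $k=1$ is the Eliashberg–Floer–McDuff theorem [McD91]. The case $k=2$ with $n$ odd is due to Kwon–Oba [KO26] and to Bimmermann–Stratmann–Zehmisch, following Kwon–Zehmisch (see the account in [KO26]). Kwon and Oba also announce simple connectivity for $k=2$ and all $n\geq3$. Zhou [Zho26] recently obtained rigidity results for fillings of $ST^*\mathbb{RP}^n$ and of other boundaries of divisor complements in $\mathbb{CP}^n$. To our knowledge, the theorem is new for $ST^*S^n$ with $n$ even and for every $k\ge3$, even among Stein fillings. This range includes Ustilovsky's exotic contact spheres [Ust99].

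Two consequences hold for all $n\geq3$. The first says that the open book of [vKN05] has the least possible number of twists.

**Corollary A.** *Let $k\ge3$. If $W_k^{2n-1}$ is supported by an open book with Weinstein page $P$ and monodromy a product of $m$ right-handed Dehn twists, then $m=k-1+b_{n-1}(P)\ge k$.*

**Corollary B.** *If there is an exact symplectic cobordism from $W_k^{2n-1}$ to $W_l^{2n-1}$ with $k>l$, then $n$ and $l$ are odd and $k=l+1$.*

In particular there is none from $W^5_{2a}$ to $W^5_{2b}$ for $a>b$. This answers a question of Kwon and van Koert [KvK16], whose case $b=1$ was settled in [KO26].

As in [McD91], we cap the filling and sweep it out by holomorphic spheres. Here the cap is a bundle of quadrics. Three further arguments then determine the topology.

* Steenrod operations remove the homology below the middle dimension. At odd primes we use the covariant constancy theorem of Seidel and Wilkins [SW22], whose computation for $S^2$ is the model for ours.
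* A count of nodal spheres gives the middle Betti number. It rests on the familiar relation between nodal rational curves and elliptic curves, compare [Ion98].
* For even $n$, the WDVV equation turns a unimodular lattice into a ring of discriminant one, which Minkowski's theorem identifies.

## 1. Notation & Definitions

### 1.1. Brieskorn manifolds

We write $Y=W_k^{2n-1}$ and $r=\lfloor n/2\rfloor$. The contact structure is given by the complex tangencies. It is isotopic to the one used in [vKN05], see [KvK16]. A **filling** is a compact connected strong symplectic filling on which $\omega$ vanishes on $\pi_2$. By [McD91] we may assume $k\ge2$.

The manifold $Y$ is $(n-2)$-connected. The Milnor fibre $V_k$ is the linear plumbing of $k-1$ copies of $T^*S^n$. This gives the following.

* For even $n$, the intersection form of $V_k$ is $(-1)^rA_{k-1}$, and $H_{n-1}(Y)=\mathbb Z/k$.
* For odd $n$ and odd $k$, the form is unimodular and $Y$ is a homotopy sphere.
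* For odd $n$ and even $k$, we have $H_{n-1}(Y)\cong H_n(Y)\cong\mathbb Z$.

Attaching a Weinstein $n$-handle along the zero section of a page adds one Dehn twist to the monodromy [vK17]. By [vKN05], a filling $V$ of $W_k^{2n-1}$ therefore gives a filling $V^+=V\cup(n\text{-handle})$ of $W_{k+1}^{2n-1}$.

### 1.2. Holomorphic curves

Let $X$ be a closed symplectic $2n$-manifold and $h\in H^2(X;\mathbb Z)$. We call $X$ **monotone** if, on spherical classes, $\omega$ is a positive multiple of $h$ and $c_1=(n-1)h$. Then $\langle\cdots\rangle_d$ denotes the sum of the genus zero Gromov–Witten invariants over the classes with $h(A)=d$. The quantum product is $*$, with $\deg q=2n-2$.

We use the standard theory [MS12], including the WDVV equation. We also use generic transversality of evaluation and 1-jet maps for simple curves that meet the region where $J$ is perturbed [MS12, CM07]. The following three results are needed as well.

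**(S)** [SW22, Section 1 and Theorem 1.4]. Let $X$ be monotone, $p$ an odd prime and $\alpha\in H^j(X;\mathbb F_p)$. There is an endomorphism $Q\Sigma_\alpha$ of $H^*(X;\mathbb F_p)[q,t,\theta]$, where $\deg t=2$ and $\deg\theta=1$, which commutes with $\nabla=tq\partial_q+h*$. At $t=\theta=0$ it is quantum multiplication by $\alpha^{*p}$. At $q=0$ it is the cup product with
$$c\,t^{j(p-1)/2}\alpha+(\text{terms with classes of degree}>j),\qquad c\neq0 .$$

**(Z)** [Zin09, Theorem 1.2]. Suppose that $J$-holomorphic maps from smooth or irreducible nodal genus one curves converge to a stable map that consists of a contracted subcurve of arithmetic genus one and a single nonconstant sphere. Then the derivative of the sphere vanishes at the attaching point.

**(G)** Gluing [RT95, Section 6], [Par16, Appendix B]. Suppose that a simple map from an irreducible nodal genus one curve is an isolated, transversely cut out point of its stratum. Then the gluing parameter identifies a neighbourhood of it, in the space of genus one stable maps with the same constraints, with a disc. This identification preserves orientation exactly when the point counts positively.

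## 2. Fillings of the Brieskorn manifolds $W_k^{2n-1}$

Fix a filling $V$. Sections 2.1 and 2.2 apply to all $k$. In Sections 2.3–2.5 we assume $k\equiv n\pmod2$, and Section 2.6 removes this assumption.

### 2.1. The cap

Let $E$ be an elliptic curve and $o\in E$. For even $k$, let $L=\mathcal O(\frac k2o)$ and $s=\sigma^2$, where $\sigma$ is the canonical section of $L$. For odd $k$, choose a line bundle $L$ and a section $s$ of $L^2$ with a zero of order $k$ at $o$, a simple zero $o'$, and no other zeros. Put
$$\bar X=\{s\,w_0^2+w_1^2+\dots+w_n^2=0\}\subset\mathbb P(\mathcal O\oplus L^{\oplus n}),\qquad \pi:\bar X\to E .$$
The divisor $D=\{w_0=0\}$ is $Q\times E$, where $Q$ is the smooth quadric of complex dimension $n-2$. Its normal bundle is $\mathcal O(1)\boxtimes L^{-1}$. We write $h$ for the class dual to $D$ and also for the hyperplane class of $Q$.

Choose a closed disc $B\not\ni o'$ around $o$, with a coordinate and a trivialization in which $s=z_0^k$. Let $\bar Z=\pi^{-1}(B)$. Then
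$$\bar Z\setminus D=\{z_0^k+z_1^2+\dots+z_n^2=0,\ z_0\in B\}$$
is contractible, and its origin is the only singular point of $\bar X$.

Take a Kähler form on the projective bundle that is a multiple of the standard form near this point. Removing a small ball leaves a cap $C\subset\bar X$ with concave boundary $Y$. After rescaling $V$ and adding a collar, we obtain a closed symplectic manifold
$$X=C\cup_YV,\qquad X/V\cong\bar X .$$
Extend $\pi|_C$ continuously to $X$ so that $\pi(V)$ lies in a closed disc $B_0\subset\operatorname{int}B$, and put $Z=\pi^{-1}(B)\subset X$. Let $J$ be a compatible almost complex structure that is the given complex structure on $C$ and is generic in $\operatorname{int}V$. Let $i:F\to X$ be a fibre over a point of $\operatorname{int}B\setminus B_0$. It is a smooth quadric of complex dimension $n-1$.

**Lemma 1.**

* (a) *On spherical classes, $\omega$ is a positive multiple of $h$. If $H_2(V)$ is finite, then $X$ is monotone.*
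* (b) *An irreducible $J$-curve of degree zero over $E$, such as a sphere, lies in $\pi^{-1}(B_0)$ or in a single fibre.*
* (c) *If $X$ is monotone, then*
$$\langle i_!y,\xi_2,\dots,\xi_m\rangle_d^X=\langle y,\xi_2|_F,\dots,\xi_m|_F\rangle^F_d .\tag{1}$$

*Proof.* (a) Since $Y$ is simply connected, a spherical class is a sum of spherical classes in $V$ and in $C$. On the former, $\omega$ and $h$ vanish. On the latter, the claims follow from $\pi_2\,\mathbb P(\mathcal O\oplus L^{\oplus n})=\mathbb Z$ and adjunction.

(b) The projection of the curve is holomorphic over $E\setminus B_0$. Having degree zero, it is locally constant there.

(c) By (b), all genus zero stable maps that meet $F$ lie in $F$. They are unobstructed, because $TX|_F$ is globally generated. ∎

### 2.2. The lines

A **line** is a $J$-sphere with $h=1$ and $c_1=n-1$. Lines are simple and have minimal area, so they form a compact space $\mathcal M$.

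Lines that meet $\operatorname{int}V$ are regular by genericity. The others are projective lines in fibres. Along these $TX$ is globally generated, unless the line passes through the vertex of the fibre over $o'$. In that case its normal bundle is the kernel of a map $\mathcal O(1)^{n-1}\oplus\mathcal O\to\mathcal O(2)$. This map is onto on global sections: the first summands give all quadratic forms that vanish at the vertex, and the last gives $w_0^2$. So this line is regular too.

Hence $\mathcal M$ is a closed oriented manifold of dimension $4n-8$. Let $\mathcal U\to\mathcal M$ be the universal sphere, with evaluation map $\mathrm{ev}:\mathcal U\to X$. For a class $\xi\in H^j(X)$ with any coefficient ring, let
$$\tilde\xi\in H^{j-2}(\mathcal M)$$
be the fibre integral of $\mathrm{ev}^*\xi$. If $X$ is monotone, then $\langle\xi_1,\dots,\xi_m\rangle_1=\int_{\mathcal M}\tilde\xi_1\cdots\tilde\xi_m$.

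Let $\mathcal M^\circ$ be the open set of lines that lie in $\operatorname{int}Z$ and are not contained in $D$. Each of them meets $D$ once, transversally. This defines a map $\mathcal M^\circ\to Q\times B\simeq Q$, by which we regard classes on $Q$ as classes on $\mathcal M^\circ$.

By Lemma 1(b), $\mathrm{ev}^{-1}(\operatorname{int}Z\setminus D)$ is the complement of the section at infinity over $\mathcal M^\circ$. It is thus a line bundle with Euler class $-h$, and it maps properly to $\operatorname{int}Z\setminus D$. Its Thom class $U$ satisfies $U^2=-hU$, and over $\mathcal M^\circ$ we have
$$\mathrm{ev}^*\xi=\xi|_Q+U\tilde\xi .$$

Classes in $H^*(V,Y)$ are said to be **supported in $V$**. We also regard them as classes on $X$. For such a class $\alpha$ we have $\mathrm{ev}^*\alpha=U\tilde\alpha$, where $\tilde\alpha$ has compact support in $\mathcal M^\circ$. Therefore
$$\widetilde{\alpha\xi}=\tilde\alpha\,(\xi|_Q-h\tilde\xi).\tag{2}$$

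The lines through a point of $F\setminus D$ form a submanifold $Q'\subset\mathcal M^\circ$. It maps isomorphically onto a smooth hyperplane section of $Q$, and it is dual to the transform of the point class. If $\alpha,\beta$ are supported in $V$ and $\deg\alpha+\deg\beta\ge2n$, then (2) gives
$$\int h\,\tilde\alpha\tilde\beta\,\eta=-(\alpha\cdot\beta)\int_{Q'}\eta\qquad\text{for all }\eta\in H^*(\mathcal M^\circ).\tag{3}$$
Here $\alpha\cdot\beta=\int_X\alpha\beta$, which is zero if the degrees add up to more than $2n$. Note that $\tilde\gamma|_{Q'}=0$ whenever $\gamma$ is supported in $V$. Since $h^{n-2}=2[\mathrm{pt}]$ on $Q$, we get, with rational coefficients,
$$\int\tilde\alpha\tilde\beta\,[\mathrm{pt}]=-\alpha\cdot\beta .\tag{4}$$

Finally, suppose that $\xi|_Z$ is the Gysin image of $y\in H^*(Q\times B)$. Then $\tilde\xi=y$ on $\mathcal M^\circ$. As $\bar Z\setminus D$ is contractible, every class of positive degree pulled back from $\bar Z$ is such a Gysin image.

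**Lemma 2.** *$V$ is simply connected.*

*Proof.* We have $\pi_1X=\pi_1C*\pi_1V$, and $\pi_1C$ surjects onto $\pi_1E$. Consider the covering of $X$ that belongs to $\pi_1C$, together with a lift of $C$. Every line meets $D$ in a nonempty connected set, so $\mathrm{ev}$ lifts to this covering. The cap product of $[\mathcal U]$ with the pull-back of $\widetilde{h^{n-2}}$ maps to $2[X]$, because $\int_{Q'}h^{n-3}=2$. The covering is therefore compact. A nontrivial free factor has finite index only if the other factor is trivial. ∎

### 2.3. The homology below the middle dimension

From now until Section 2.6 we assume $k\equiv n\pmod 2$.

**Proposition 3.** *$H_j(V,Y;\mathbb Z)=0$ for $j<n$.*

*Proof.* Suppose not. Let $j<n$ be minimal such that $H_j(V,Y;\mathbb F_p)\ne0$ for some prime $p$. Then $j\geq2$ by Lemma 2, and $H_m(V;\mathbb Z)=0$ for $0<m<j$. The map $H_j(V;\mathbb F_p)\to H_j(V,Y;\mathbb F_p)$ is onto. By duality there are classes
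$$\alpha\in H^j(V,Y;\mathbb F_p),\qquad\beta\in H^{2n-j}(V,Y;\mathbb F_p),\qquad\alpha\cdot\beta=1 .$$
For $n\ge4$, let $\Pi\in H^*(Q;\mathbb Z)$ be dual to a linear subspace $\mathbb P^{r-1}\subset Q$. Then $\ell=h^{r-2}\Pi$ is dual to a line in $Q$, so $h\ell=[\mathrm{pt}]$ and $\int_{Q'}\ell=1$.

*Case 1: $j=2$.* The class $\tilde\alpha$ is the locally constant function that evaluates $\alpha$ on a line. It vanishes on the components of $\mathcal M^\circ$ that meet $Q'$. Apply (3) with $\eta$ zero on the other components, and on these equal to $\ell$ if $n\ge4$ and to $1$ if $n=3$. We get $1=0$ in the first case and $2=0$ in the second.

So only $n=3$, $p=2$ remains. Then $Y$ is a homotopy sphere, $H_2(V)$ is a finite $2$-group, and $X$ is monotone. Let $\beta\in H^4(X;\mathbb Z)$ now be dual to any element of $H_2(V)$.

We claim that $y*\beta=0$ mod $2$ for every $y\in H^4(X;\mathbb Z)$. The classical term vanishes for degree reasons. The $q$-term vanishes because $\beta$ is torsion, so $\tilde y\tilde\beta$ has integral zero over each component of $\mathcal M$. The $q^2$-term is $\langle y,\beta,\mathrm{pt}\rangle_2$, which vanishes by (1).

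Let $P$ be dual to $\{\mathrm{pt}\}\times E\subset D$. There is one conic through three general points of $F=\mathbb P^1\times\mathbb P^1$. So (1) gives $P*P=qy+q^2$ for some integral class $y$. By associativity,
$$0=P*(P*\beta)=q^2\beta\pmod 2 .$$
Since $H_2(V;\mathbb F_2)$ injects into $H_2(X;\mathbb F_2)$, it is zero. This is a contradiction.

In the remaining cases $j\ge3$. Thus $n\geq4$, $H_2(V)=0$, and $X$ is monotone.

*Case 2: $p$ is odd.* First, $h*\beta=0$. The classical term vanishes because $D$ misses $V$, and the terms with $q^d$ for $d\ge2$ have negative degree. The $q$-term is tested on cycles of dimension $4-j\le1$. Since $H_1(X)=H_1(E)$, these cycles can be chosen outside $Z$, and then no line meets both them and $V$.

By (S), the class $S=Q\Sigma_\alpha(\beta)$ satisfies $\nabla S=0$, and its $q^0$-term is $c\,t^{j(p-1)/2}[\mathrm{pt}]$. After inverting $t$, these conditions determine $S$ modulo $q^p$, because $dt+h\cup$ is invertible for $0<d<p$.

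Put $N=n-1$. By (1), $h*$ acts on the classes $i_!(h^m)$ as in the quadric $F$. There
$$h*h^m=h^{m+1}\ \ (m\le N-2),\qquad h*h^{N-1}=h^N+2q,\qquad h*h^N=2qh .$$
Hence $S=\sum x_{d,m}\,q^d\,i_!(h^m)$ modulo $q^p$, where for $0<d<p$
$$dt\,x_{d,0}+2x_{d-1,N-1}=0,\qquad dt\,x_{d,1}+x_{d,0}+2x_{d-1,N}=0,$$
$$dt\,x_{d,m}+x_{d,m-1}=0\qquad(2\le m\le N).$$
Solving these equations gives
$$x_{d,N}=\frac{2(2d-1)}{d}\,(-dt)^{-N}x_{d-1,N}.$$
For $d=(p-1)/2$, the coefficient of $q^d$ in $\int_XS$ is therefore a nonzero multiple of $t^{(j-N)(p-1)/2}$.

But $S$ contains no negative powers of $t$. So $j=N$, and setting $t=\theta=0$ shows $\alpha^{*p}*\beta\ne0$. On the other hand,
$$\alpha*\alpha=\alpha^2+q\langle\alpha,\alpha,\mathrm{pt}\rangle_1=0,$$
by $H^{2n-2}(V,Y)=H_2(V)=0$ and (1). This is a contradiction.

*Case 3: $p=2$ and $j\le2r-1$.* From $Sq\,U=(1+h)U$ we get $\widetilde{Sq\,\alpha}=(1+h)Sq\,\tilde\alpha$, and so
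$$Sq^{2r-2}\tilde\alpha=\sum_{m=0}^{r-1}h^m\,\widetilde{Sq^{2r-2-2m}\alpha}.$$
Put $\gamma=Sq^{2r-2}\alpha$. Multiply by $\tilde\beta\,\Pi$ and integrate. By (3), the terms with $0<m<r-1$ vanish and the term with $m=r-1$ gives $1$. Thus, for any $j$,
$$\int(Sq^{2r-2}\tilde\alpha)\,\tilde\beta\,\Pi=1+\int\tilde\gamma\tilde\beta\,\Pi .\tag{5}$$

For $j\le2r-1$ we have $\deg\tilde\alpha<2r-2$. So the left side vanishes, and $\tilde\gamma=h\,Sq^{2r-4}\tilde\alpha$. Let $\xi\in H^*(X;\mathbb F_2)$ have degree complementary to $\gamma$. This degree is positive, and (2) gives
$$\gamma\cdot\xi=\int\widetilde{\gamma\xi}\,\ell=\int (Sq^{2r-4}\tilde\alpha)\,(\xi|_Q-h\tilde\xi)\,[\mathrm{pt}]=0 ,$$
since the point class of $Q$ is annihilated by $\xi|_Q$ and by $h$. Hence $\gamma=0$ in $H^*(X;\mathbb F_2)$, and (5) reads $0=1$.

*Case 4: $p=2$, $n=2r+1$ and $j=2r$.* Now $Y$ is a homotopy sphere, and $2\Pi=h^r$ on $Q$. The classes $\beta$ and $\gamma$ are dual to homology classes of $V$ in degrees $j$ and $4\le j$. By the minimality of $j$ they lift to integral classes. For these lifts, (3) gives
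$$2\int\tilde\gamma\tilde\beta\,\Pi=\int h^r\tilde\gamma\tilde\beta=0 .$$
So (5) says that
$$\int\tilde\alpha^2\tilde\beta\,\Pi=1\quad\text{for every }\alpha\text{ with }\alpha\cdot\beta=1 .$$

If $\beta=Sq^1\beta'$, the integrand is $Sq^1(\tilde\alpha^2\tilde\beta'\Pi)$, which has integral zero on an oriented manifold. Otherwise Poincaré duality lets us choose $\alpha$ with $Sq^1\alpha=0$. Then $\alpha$ lifts to $\mathbb Z/4$, and (3) gives
$$2\int\tilde\alpha^2\tilde\beta\,\Pi=\int h^r\tilde\alpha^2\tilde\beta=0\quad\text{in }\mathbb Z/4 .$$
Either way the integral vanishes mod $2$, a contradiction. ∎

By duality, $H_n(V)$ is free and $H_{n-1}(V)$ is a quotient of the finite group $H_{n-1}(Y)$. All other reduced homology groups of $V$ vanish.

### 2.4. The middle Betti number

Let $H_V\subset H^n(X;\mathbb Q)$ be the image of $H^n(V,Y;\mathbb Q)$. As $Y$ is a rational homology sphere, there is an orthogonal splitting
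$$H^*(X;\mathbb Q)=H_V\oplus H^*(\bar X;\mathbb Q).$$
The class of the diagonal in $X\times X$ splits accordingly. Write its first part as $\sum a_{\mu\nu}\,e_\mu\times e_\nu$ for a basis $(e_\mu)$ of $H_V$. Then $\sum a_{\mu\nu}\,e_\mu\cdot e_\nu=(-1)^nb_n(V)$.

We use two kinds of families $\mathcal B$ of lines.

* **(i)** $K\subset Q$ is a point, and $\mathcal B=\mathrm{ev}^{-1}(K\times E)$.
* **(ii)** $n$ is even, $K=\{[\sqrt{-1}:x]\mid x\in S^{n-2}\}\subset Q$, and $g$ is a smooth map from a closed oriented $n$-manifold to $\operatorname{int}V$. The family $\mathcal B$ consists of the lines with one marked point on $K\times E$ and a second one on $g$, that is, it is the corresponding fibre product.

In both cases the normal bundle of $D$ is trivial over $K\times B$.

The constraints are transverse. This holds by genericity for lines that meet $\operatorname{int}V$, by global generation for lines in $D$, and by the $\mathrm{SO}(n)$-action on $C$ for the rest. So $\mathcal B$ is a closed oriented manifold of dimension $2n-4$.

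Lines in $C$ are embedded. Among the other lines, having a critical point is a condition of codimension $2n-2$, and having a double point is one of codimension $2n-4$. For generic $J$, all lines in $\mathcal B$ are therefore immersed. Their double points are finite in number, transversely cut out, and away from the marked points.

Let $\mathcal S\to\mathcal B$ be the sphere bundle, $f:\mathcal S\to X$ the evaluation map, and $\mathcal N=f^*TX/T^{\mathrm{vert}}\mathcal S$ the normal bundle of the lines. Put
$$I_V(\mathcal B)=\sum a_{\mu\nu}\int_{\mathcal B}\tilde e_\mu\tilde e_\nu,\qquad \mathrm e(\mathcal B)=\int_{\mathcal S}c_{n-1}(\mathcal N).$$
Define $I_{\bar X}(\mathcal B)$ like $I_V(\mathcal B)$, using the second part of the diagonal.

**Lemma 4.** *$I_V(\mathcal B)+I_{\bar X}(\mathcal B)=\mathrm e(\mathcal B)$.*

*Proof.* The left side is the intersection number of $f\times f:\mathcal S\times_{\mathcal B}\mathcal S\to X\times X$ with the diagonal. The fibrewise diagonal is a clean intersection with excess bundle $\mathcal N$, and it contributes $\mathrm e(\mathcal B)$. The remaining contribution is $2\delta$, where $\delta$ is the signed number of double points. We show that $\delta=0$.

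Let $\mathcal T$ be the space of $J$-holomorphic maps from smooth or irreducible nodal genus one curves that are homologous to a line and satisfy the constraints defining $\mathcal B$. Its nodal members correspond to the double points.

Since $h=1$, all these maps are simple. None lies in $C$, because a curve of degree one in projective space is an embedded sphere. So they meet $\operatorname{int}V$, they lie in $Z$, and they meet $D$ once, transversally. By genericity and (G), $\mathcal T$ is an oriented topological manifold of dimension $2(n-1)-(2n-4)=2$.

It is compact. By Lemma 1(a), a limit has exactly one nonconstant component. If that component is rational, it belongs to $\mathcal B$. A contracted subcurve of genus one would give it a critical point by (Z), which is impossible. A contracted rational subcurve would force two marked points to have the same image, or a marked point to lie at a double point. The first is impossible because $V\cap D=\emptyset$, and the second was excluded above.

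Now fix a trivialization of the normal bundle of $D$ over $K\times B$. For a curve in $\mathcal T$, the normal derivative at its intersection with $D$ is a nonzero cotangent vector. It determines a generator $\varpi$ of the dualizing sheaf. The Weierstrass discriminant of the curve with respect to $\varpi$ is a continuous function $\mathcal T\to\mathbb C$. It vanishes exactly at the nodal curves, where it is a unit times the gluing parameter. By (G), its zeros have total multiplicity $\delta$. As $\mathcal T$ is closed, $\delta=0$. ∎

Let $X_0\supset Z_0$ be built from the same cap and the filling $V_k$. Let $\hat Z$ be the union of $Z$ and $Z_0$ along their common part $Z\cap C$. The tangent bundles glue to a complex vector bundle $T$ on $\hat Z$.

**Lemma 5.** *Let $\mathcal B$ be a closed oriented $(2n-4)$-manifold that parametrizes immersed lines in $\hat Z$, each meeting $D$ transversally in one point of $K\times B$. Then $I_{\bar X}(\mathcal B)=\mathrm e(\mathcal B)=0$.*

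*Proof.* If $\xi$ comes from $\bar Z$, then $\tilde\xi$ is pulled back from $K$, by the remark before Lemma 2. Since $\dim K<2n-4$, this gives $I_{\bar X}(\mathcal B)=0$.

The section at infinity of $\mathcal S$ has trivial normal bundle. Hence $c_1(T^{\mathrm{vert}}\mathcal S)=2f^*h$ and $(f^*h)^2=0$. It follows that $c_{n-1}(\mathcal N)=f^*\xi$ with $\xi=c_{n-1}(T)-2h\,c_{n-2}(T)$. The closed manifold $V\cup_YV_k$ has $H_2=0$, and so it has no rational cohomology in degree $2n-2$. Thus $\xi$ comes rationally from $\bar Z$, and $\mathrm e(\mathcal B)=\int_{\mathcal B}\tilde\xi=0$. ∎

**Proposition 6.** *We have $b_n(V)=k-1$. If $n$ is even, $K$ is the sphere in (ii) and $x\in H_V$, then*
$$\sum a_{\mu\nu}\int\tilde x\,\tilde e_\mu\tilde e_\nu\,[K]=0 .\tag{6}$$

*Proof.* A family of type (ii) satisfies the hypothesis of Lemma 5. So $I_V=0$ by Lemma 4. This is (6) for the class dual to $g$, and such classes span $H_V$.

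Now let $\mathcal B$ and $\mathcal B_0$ be the families of type (i) in $X$ and $X_0$. They have the same lines in $\operatorname{int}C$. Choose a compact domain $\mathcal B'\subset\mathcal B$ that consists of lines in $\mathcal M^\circ$ and contains all lines meeting $V$ in its interior. The complement of $\mathcal B'$ is also a domain in $\mathcal B_0$. Let $\mathcal B_0'$ be the rest of $\mathcal B_0$.

Lemma 5 applies to $\mathcal B'\cup-\mathcal B_0'$. It shows that $I_{\bar X}$ and $\mathrm e$ take the same values on $\mathcal B$ and on $\mathcal B_0$. By Lemma 4, $I_V(\mathcal B)=I_{V_k}(\mathcal B_0)$. By (4), these two numbers are $-(-1)^nb_n(V)$ and $-(-1)^n(k-1)$. ∎

For odd $n$ and odd $k$, this determines the homology of $V$ and its unimodular skew intersection form.

### 2.5. The intersection form for even $n$

Let $n=2r$, let $k$ be even, and put $(x,y)=(-1)^r\,x\cdot y$. Let $\Pi_\pm$ be the two classes of maximal linear subspaces in $Q$. We orient the sphere $K$ so that
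$$[K]=\Pi_+-\Pi_-,\qquad\Pi_++\Pi_-=h^{r-1},\qquad\Pi_+[K]=(-1)^{r-1}[\mathrm{pt}].$$
Let $\rho$ and $\epsilon\in H^n(X;\mathbb Z)$ be dual to $\Pi_+\times E$ and $K\times E$, and let $\Phi=i_!(h^{r-1})$. From the normal bundle of $D$ and $\deg L=k/2$ we find
$$(\epsilon,\epsilon)=k,\qquad\epsilon\cdot\Phi=\epsilon\cdot h^r=\Phi\cdot\Phi=0,\qquad\Phi\cdot h^r=2 .$$

The only singular fibre of $\bar X$ is the cone over $Q$. It has one more rational cohomology class than $F$, in degree $n$. The Leray spectral sequence therefore shows that $H^n(\bar X;\mathbb Q)$ has the basis $\epsilon,\Phi,h^r$, and that $H^2(X;\mathbb Q)$ has the basis $h,[F]$.

In the unimodular lattice $H^n(X;\mathbb Z)/\text{torsion}$, form
$$\Lambda=\Phi^\perp/(\Phi^\perp\cap\mathbb Q\Phi).$$
This lattice is again unimodular. We have $\Lambda\otimes\mathbb Q=H_V\oplus\mathbb Q\epsilon$, which has rank $k$ by Proposition 6. Classes in $\Phi^\perp$ restrict to zero on $F$. By (1), the formula
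$$(x\circ y,z)=\langle\rho,x,y,z\rangle_1\in\mathbb Z$$
thus defines a commutative product on $\Lambda$.

*The product is associative.* Apply the WDVV equation in degree $2$ to $x,y,z,w\in\Phi^\perp$, with two extra insertions of $\rho$.

The coefficients of $x*y$ are a multiple of the point class and a class of degree $2$. The latter restricts to zero on $F$ by (1), so it is a multiple of $[F]$. Since $z|_F=0$, formula (1) shows that all terms with both copies of $\rho$ on one side vanish.

In the other terms, each side is a four-point invariant of degree one, and the node carries classes of degree $n$. The plane spanned by $\Phi$ and $h^r$ does not contribute. Indeed, every term of its inverse pairing contains $\Phi$, so (1) applies again. What remains says that $(x\circ y,z\circ w)$ is symmetric in all four arguments. This is associativity.

*The class $\epsilon$ is the unit.* On $\mathcal M^\circ$ we have $\tilde\rho=\Pi_+$ and $\tilde\epsilon=[K]$. For $x,y\in H_V$, formula (4) gives $(\epsilon\circ x,y)=(x,y)$. Also $(\epsilon\circ x,\epsilon)=0$, because $\Pi_+[K]^2=0$ on $Q$. So $\epsilon\circ x=x$, and $\epsilon\circ\epsilon$ is a multiple of $\epsilon$. Since $H_V\ne0$, associativity gives $\epsilon\circ\epsilon=\epsilon$.

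*The pairing is the trace form.* For $x\in H_V$ we have $(x\circ\epsilon,\epsilon)=0$. So the trace of $x\circ$ is, up to sign,
$$\sum a_{\mu\nu}\int\tilde x\,\tilde e_\mu\tilde e_\nu\,\Pi_+,\qquad\text{where }\Pi_+=\tfrac12\big([K]+h^{r-1}\big).$$
This vanishes by (6) and (3). Moreover $\operatorname{tr}(\epsilon\circ)=k=(\epsilon,\epsilon)$. Hence $\operatorname{tr}(x\circ)=(x,\epsilon)$ for all $x\in\Lambda$, and the trace of multiplication by $x\circ y$ is $(x,y)$.

So $\Lambda$ is an order of discriminant $\pm1$ in a product of number fields. By Minkowski's theorem it is the ring $\mathbb Z^k$, with the standard pairing and $\epsilon=(1,\dots,1)$. Therefore $H_n(V)$ embeds with finite index in $\epsilon^\perp=A_{k-1}$, which has determinant $k$.

Let $m=|H_{n-1}(V)|$. The exact sequence of $(V,Y)$ gives
$$k=|H_{n-1}(Y)|=m^2\det H_n(V).\tag{7}$$
It follows that $m=1$ and $H_n(V)=A_{k-1}$.

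### 2.6. The other parity

Suppose $k\not\equiv n\pmod2$. The preceding sections apply to $V^+$. Consider
$$v:H_n(V^+)\to H_n(V^+,V)=\mathbb Z .$$
Then $H_n(V)=\ker v$ and $H_{n-1}(V)=\operatorname{coker}v$, and all other reduced homology groups of $V$ vanish. The attaching sphere generates the cokernel, so $H_{n-1}(Y)\to H_{n-1}(V)$ is onto.

*Even $n$.* The cokernel is finite, of order $m$ say, and (7) holds. Write $v=mv_0$ with $v_0$ primitive in the dual lattice $A_k^*$. Then
$$k/m^2=\det\ker v=(k+1)(v_0,v_0).$$
The minimal norm in $A_k^*$ is $k/(k+1)$, and the orthogonal complement in $A_k$ of a minimal vector is $A_{k-1}$. So $m=1$ and $H_n(V)=A_{k-1}$.

*Odd $n=2r+1$.* Suppose that a prime $p$ divides $v$, and use coefficients in $\mathbb F_p$. Then $H_n(V)\to H_n(V^+)$ is onto, so there are $x,y\in H^n(V,Y)$ with $x\cdot y\ne0$. Also $H_{n-1}(Y)\to H_{n-1}(V)$ is an isomorphism, so every class in $H^{n-1}(C)$ extends over $X$.

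Since $k$ is even, $s=\sigma^2$. The equations
$$w_{2a-1}=\sqrt{-1}\,w_{2a}\quad(1\le a\le r),\qquad w_n=\pm\sqrt{-1}\,\sigma w_0$$
define two $\mathbb P^r$-bundles in $\bar X$. Let $\xi_\pm\in H^{n-1}(X)$ extend their dual classes on $C$, and put $\xi=\xi_+-\xi_-$.

Both bundles meet $D$ in the same submanifold, so $\xi|_Q=0$. On $F$, the classes $\xi_\pm$ are the two classes of maximal linear subspaces. Hence $\tilde\xi_\pm$ restrict to the two such classes on the quadric $Q'$, and $\int_{Q'}\tilde\xi\tilde\xi_+=\pm1$.

Now $x\xi\in H^{2n-1}(V,Y)=H_1(V)=0$. So (2) gives $h\tilde x\tilde\xi=0$, and (3) yields
$$0=\int h\,\tilde x\tilde y\,\tilde\xi\tilde\xi_+=\pm\,x\cdot y .$$
This is a contradiction.

Thus $v$ is onto and $H_{n-1}(V)=0$. The lattice $\ker v$ is the sum of a radical of rank one and a unimodular skew form of rank $k-2$, as for $V_k$.

### 2.7. The filling is diffeomorphic to the Milnor fibre

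We now know, for all $n$ and $k$, that $V$ is $(n-1)$-connected with the homology and intersection form of $V_k$. So $V$ is homotopy equivalent to a wedge of $n$-spheres.

*The tangent bundle is trivial.* For odd $n$ this follows from $\pi_{n-1}\mathrm U(n)=0$. For $n=2r$, by Bott's theorem it suffices to show $c_r(V)=0$.

The complex tangent bundles of $V$ and $V_k$ glue to a stable complex structure on $\hat V=V\cup_Y-V_k$. This manifold has signature zero, and $c_n[\hat V]=\chi(V)-\chi(V_k)=0$. Its rational cohomology lies in degrees $0$, $n$ and $2n$. The power sums of the Chern roots in degrees $r$ and $2r$ are $\pm rc_r$ and $rc_r^2-2rc_n$. With $\log(x/\tanh x)=\sum\lambda_mx^m$, the signature theorem reads
$$0=\big(r\lambda_{2r}+\tfrac12r^2\lambda_r^2\big)\,c_r(V)^2 .$$

Let $\zeta^*(u)=(1-2^{1-u})\zeta(u)$, which lies in $(0.8,1)$ for $u\geq 2$. We have $\lambda_{2m}=(-1)^{m-1}(2/\pi)^{2m}\zeta^*(2m)/m$, and the odd coefficients vanish. The bracket therefore equals $(2/\pi)^{2r}\zeta^*(2r)$ for odd $r$, and $(2/\pi)^{2r}\big(2\zeta^*(r)^2-\zeta^*(2r)\big)$ for even $r$. In both cases it is positive. As the intersection form is definite, $c_r(V)=0$. This proves part (1) of the theorem.

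*The diffeomorphism type.* By Smale [Sma62], $V$ is obtained from a ball by attaching $n$-handles. By Wall [Wal62], such a manifold is determined by its intersection form and the normal bundles of its embedded $n$-spheres.

Since $V$ is parallelizable, these normal bundles lie in the kernel of $\pi_{n-1}\mathrm{SO}(n)\to\pi_{n-1}\mathrm{SO}$. This kernel is detected by the Euler number for even $n$, and it is zero for $n=3,7$. In these cases $V\cong V_k$. For the other odd $n$ the kernel is $\mathbb Z/2$, and the normal bundles define a quadratic refinement $\phi$ of the intersection form.

If $k$ is odd, $\phi$ is classified by its Arf invariant. This invariant determines whether $Y$ is the standard sphere or the Kervaire sphere [KM63]. The two spheres are distinct unless $n\in\{3,7,15,31,63\}$ [Bro69, HHR16]. Outside these dimensions the Arf invariants of $V$ and $V_k$ therefore agree.

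If $k$ is even, the radical is generated by a class $u$ coming from $H_n(Y)$. By the Hurewicz theorem and the Whitney trick, $u$ is represented by an embedded sphere in a collar of $Y$. So $\phi(u)$ does not depend on the filling, and in $V_k$ it equals $k/2$ mod $2$. If $\phi(u)=1$, the quadratic form is unique up to isomorphism. If $\phi(u)=0$, it is classified by the Arf invariant of $u^\perp/u$, which is the Arf invariant of $V^+$. The case of odd $k$ now applies, and part (2) follows. ∎

*Proof of Corollary A.* The Lefschetz fibration is a filling $V$, obtained from $P\times D^2$ by attaching $m$ handles of index $n$. The theorem gives an exact sequence
$$0\to\mathbb Z^{k-1}\to\mathbb Z^m\to H_{n-1}(P)\to0 ,$$
so $m=k-1+b_{n-1}(P)$. Suppose the free group $H_{n-1}(P)$ were zero. Then each vanishing cycle would bound in its own fibre, and the intersection matrix of $V$ would be diagonal. This is not possible for the form of $V_k$ when $k\ge3$. ∎

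*Proof of Corollary B.* Gluing $V_k$ to the cobordism gives a filling of $W_l^{2n-1}$. By the theorem, the rank of the intersection form of $V_k$ is at most that of $V_l$. The rank for $V_k$ is $k-1$ if $n$ is even, and $2\lfloor(k-1)/2\rfloor$ if $n$ is odd. The claim follows. ∎
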